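# Higher-Order Regularity and Graded Spline Approximation for the Boltzmann Equation on Non-Convex Domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Boltzmann equation describes rarefied gases in containers and around obstacles. Trajectories that graze a wall make its solutions singular, and in non-convex domains they create discontinuities. The known regularity theory stops at bounded variation in non-convex domains and below two derivatives in convex ones.

We show that the singularities can be removed, to any prescribed order, by a change of coordinates. We treat hard spheres with diffuse reflection in any bounded domain with analytic boundary, and with prescribed inflow in any bounded subanalytic Lipschitz domain. For every $r$, phase space splits into finitely many collapsed and graded images of a cube, such that every solution with rapid decay in velocity pulls back to a $C^r$ function on each closed cube. Convexity, smallness and compatibility of the data are not required. Hence solutions are $C^r$ outside a subanalytic set of codimension at least one, and tensor-product splines of any degree approximate them with optimal order in the maximum norm.

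The proof combines a class of functions that is stable under integration with a two-grid iteration. It also gives a Galerkin method of arbitrary order for neutron transport in heterogeneous media.

**Keywords:** Boltzmann equation, Grazing singularities, Non-convex domains, Singular parameterizations, Graded meshes, Error estimates

**MSC:** 35Q20, 35B65, 41A15, 65R20, 32B20

## 1. Introduction

The Boltzmann equation is the basic model of a dilute gas, and most of its applications involve walls. Guo [13] constructed bounded solutions near equilibrium for the classical boundary conditions. These solutions are in general not smooth, because the time since a particle left the wall is a singular function of its position and velocity. Discontinuities around convex bodies are a familiar obstacle in computations [23]. Kim [17] proved that they form in non-convex domains and travel into the interior.

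Positive results are limited to low order. In strictly convex domains, Guo, Kim, Tonon and Trescases [15] obtained weighted $C^1$ estimates and showed that second derivatives need not exist up to the boundary. Chen and Kim [8] obtained weighted $C^{1,\beta}$ estimates for stationary solutions. In smooth non-convex domains with diffuse reflection, the best result we know is bounded variation [14]. For specular reflection outside a convex obstacle, Hölder continuity is proved in [18]. Higher-order results exist for kinetic Fokker–Planck equations [19], but they rely on diffusion in velocity, which is absent here.

These works leave a basic question open. *Is a solution in a general domain piecewise smooth of higher order, and can it be approximated with higher order on a mesh chosen in advance?* The difficulty is that the singularities are not confined to a known set. Collisions between two singular parts of the solution can create new singular surfaces, and so can reflections at a partly shadowed wall. There is no reason for this process to stop.

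We answer both parts affirmatively for analytic geometries. Our starting point is the idea of Apel and Zilk [1] for corner singularities of the Poisson equation. They collapse an edge of the parameter square into the corner and grade the mesh toward that edge. Tensor-product splines then regain their optimal order. We use the same device in the seven variables $(t,x,v)$, with finitely many collapsed and graded cubes.

For a subanalytic function, such parameterizations are supplied by the Yomdin–Gromov lemma [27, 12, 21, 3]. This lemma does not apply to a solution of the Boltzmann equation, and two further steps are needed.

First, we consider functions $H_\delta\circ\Theta$, where $\Theta$ is a fixed subanalytic map and $H_\delta$ is smooth on the scale $\delta$. We prove that this class is stable under integration, without any loss in the scale. The closest earlier statement concerns subanalytic functions and their logarithms [9].

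Second, we approximate the solution within this class with error $O(\delta^s)$ for any $s$. The iteration is modelled on the two-grid method of Brakhage and Atkinson [6, 2]. Its analysis combines velocity averaging [11] with the smoothing property of the gain term [20, 4], as in [20, 5]. It passes from integral to pointwise bounds by iterating Duhamel's formula, as in [13].

Section 2 collects the results that we cite. Section 3 introduces the parameterizations and the model problem and states the main theorem. Section 4 develops the function classes, and Section 5 contains the error estimates that complete the proof. Section 6 treats neutron transport. Section 7 lists what remains open.

Throughout, $C$ denotes constants that may change from line to line. They may depend on the solution, but not on the small parameters $h,\delta,\eta,\varepsilon\in(0,1]$. Exponents called $c$ are positive absolute constants. We write $\langle v\rangle=(1+|v|^2)^{1/2}$.

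## 2. Fundamentals of subanalytic sets and collision operators

### 2.1. Subanalytic sets and maps

*Subanalytic* always means globally subanalytic, that is, definable in the o-minimal structure $\mathbb R_{\rm an}$. A map is subanalytic if its graph is. It need not be continuous. We use the following standard facts [10].

- The class contains all semialgebraic sets, all bounded domains with analytic boundary, and the restrictions of analytic functions to compact cubes.
- It is closed under products, projections and finite Boolean operations, and hence under first-order definitions.
- A subanalytic subset of $\mathbb R^n$ is a null set exactly when its dimension is less than $n$. The relative boundary of a subanalytic subset of a subanalytic $j$-manifold has dimension less than $j$.
- A subanalytic map on an open set is $C^r$ outside a relatively closed subanalytic set of lower dimension.

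Unbounded sets are handled with the subanalytic diffeomorphism
$$\iota:\mathbb R^n\to(0,1)^n,\qquad \iota(y)_i=\tfrac12\big(1+y_i(1+y_i^2)^{-1/2}\big).$$

A *basic cell* is a product of factors $(0,1)$ and $\{0\}$. A continuous map $\phi$ from a basic cell in $\mathbb R^n$ to $\mathbb R^n$ is *cellular* if $\phi_i$ depends only on the first $i$ variables and is strictly increasing in the $i$-th. Cellular maps are injective. We need the Yomdin–Gromov lemma in the form given by Binyamini and Novikov.

**Theorem 2.1** ([3])**.** *Let $X\subset(0,1)^n$ be subanalytic, let $\Theta:X\to\mathbb R^q$ be bounded and subanalytic, and let $r\in\mathbb N$. Then $X$ is the union of the images of finitely many subanalytic cellular maps $\phi$ such that $\phi$ and $\Theta\circ\phi$ have bounded continuous derivatives up to order $r$.*

In particular, a bounded subanalytic set of dimension $j$ can be covered by $C\eta^{-j}$ balls of radius $\eta$.

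### 2.2. The collision operator for hard spheres

Let $d\omega$ be the normalized measure on $S^2$, and set
$$v'=\tfrac12(v+v_*+|v-v_*|\omega),\qquad v_*'=\tfrac12(v+v_*-|v-v_*|\omega).$$
The gain term and the collision frequency are
$$Q^+(u,w)(v)=\int_{\mathbb R^3}\int_{S^2}|v-v_*|\,u(v')w(v_*')\,d\omega\,dv_*,\qquad \nu[u](v)=\int_{\mathbb R^3}|v-v_*|\,u(v_*)\,dv_* .$$
The form $Q^+$ is symmetric. Conservation of energy gives
$$\max\{\langle v\rangle,\langle v_*\rangle\}\le\langle v'\rangle\langle v_*'\rangle. \tag{2.1}$$
We use the weak form and Carleman's representation [25],
$$\int Q^+(u,w)\,\psi\,dv=\iint u(v)w(v_*)\,|v-v_*|\int_{S^2}\psi(v')\,d\omega\,dv\,dv_*, \tag{2.2}$$
$$Q^+(u,w)(v)=C_0\int_{\mathbb R^3}\frac{u(v')}{|v-v'|}\int_{v+(v'-v)^\perp}w\,dS\,dv', \tag{2.3}$$
where $C_0$ is an absolute constant. We also use Lions' smoothing property [20] in the form proved by Bouchut and Desvillettes [4], extended to $u\ne w$ by polarization:
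$$\|\nabla_vQ^+(u,w)\|_{L^2(\mathbb R^3)}\le C\,\|\langle v\rangle^2u\|_{L^2(\mathbb R^3)}\|\langle v\rangle^2w\|_{L^2(\mathbb R^3)}. \tag{2.4}$$

## 3. Main concepts and results

### 3.1. Singular parameterizations

**Definition 3.1** (Patch system)**.** Let $X\subset\mathbb R^n$ be open and subanalytic. A *patch system of order $r$* for $X$ is a finite family of subanalytic homeomorphisms $\boldsymbol F_j$ from $(0,1)^n$ onto pairwise disjoint open subsets of $X$. The images must cover $X$ up to a null set, and $\iota\circ\boldsymbol F_j\in C^r([0,1]^n)$.

No lower bound on the Jacobian is imposed, so faces may collapse and the map may contain a grading.

**Example 3.2** (Corner)**.** For $1/\mu\in\mathbb N$, the map $\boldsymbol F(\zeta)=\zeta_1^{1/\mu}(\cos\vartheta\zeta_2,\sin\vartheta\zeta_2)$ sends a uniform mesh to a graded polar mesh of the type used in [1]. The corner function $\rho^\lambda\sin\lambda\varphi$ becomes $\zeta_1^{\lambda/\mu}\sin(\lambda\vartheta\zeta_2)$. This is of class $C^p$ if $\mu<\lambda/p$, which is the grading condition of [1].

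**Example 3.3** (Grazing trajectory)**.** In the domain $x_3>x_1^2/2$, take $v=(1,0,v_3)$ and put $a=x_3-x_1^2/2$ and $b=v_3-x_1$. The backward exit time $\sqrt{b^2+2a}-b$ is singular at $a=b=0$. The map
$$(a,b)=\big(2\zeta_1^2\zeta_2(1-\zeta_2),\ \zeta_1(1-2\zeta_2)\big)$$
collapses an edge into that point and turns the exit time into $2\zeta_1\zeta_2$.

### 3.2. Model problem

Let $\Omega\subset\mathbb R^3$ have outer normal $n$, let $0<T<\infty$, and set
$$D=(0,T)\times\Omega\times\mathbb R^3,\qquad D^*=(0,T)\times\overline\Omega\times\mathbb R^3,\qquad \Gamma=(0,T)\times\partial\Omega .$$
Let $\gamma_\pm\subset\Gamma\times\mathbb R^3$ be given by $\pm n\cdot v>0$, with measure $d\gamma=|n\cdot v|\,dv\,dS\,dt$. With $L=\partial_t+v\cdot\nabla_x$, the problem is
$$Lf=Q^+(f,f)-\nu[f]f\ \text{ in }D,\qquad f|_{t=0}=f_0,\qquad f=g+M\,m[f]\ \text{ on }\gamma_-, \tag{3.1}$$
where $m[f]=\int_{n\cdot v>0}f\,(n\cdot v)\,dv$ is the outgoing flux. We assume the following.

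- **(A.1)** $\Omega$ is a bounded subanalytic Lipschitz domain.
- **(A.2)** The sets $\overline\Omega\times\mathbb R^3$ and $\Gamma\times\mathbb R^3$ have finite subanalytic partitions such that $f_0$ and $g$, respectively, agree on each piece with a Schwartz function.
- **(A.3)** Either $M=0$, or $\partial\Omega$ is an analytic surface and $M$ is the restriction of a Schwartz function of $(t,x,v)$.

Diffuse reflection is the case where $g=0$ and $M$ is a wall Maxwellian, whose temperature may vary smoothly. The case $M=0$ is prescribed inflow, and it allows polyhedra. In that case we set $m=0$ and omit all statements about fluxes and $\gamma_+$.

For $\xi=(t,x,v)\in D^*$, put $\xi_s=(t-s,x-sv,v)$ and
$$\tau(\xi)=\sup\{s\in[0,t]:\ x-s'v\in\Omega\text{ for all }0<s'<s\}.$$
The function $\tau$ is bounded and subanalytic. Fix $E\in C^\infty(\mathbb R)$, bounded together with each of its derivatives, with $E(s)=e^{-s}$ for $s\ge0$. For a triple $U=(\nu,G,m)$, consisting of two functions on $D$ and one on $\Gamma$, define
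$$\mathcal TU(\xi)=E(\Lambda_\tau)f^{\rm in}(\xi)+\int_0^\tau E(\Lambda_s)\,G(\xi_s)\,ds,\qquad \Lambda_s=\int_0^s\nu(\xi_{s'})\,ds'. \tag{3.2}$$
Here $f^{\rm in}(\xi)=f_0(x-tv,v)$ if $\tau=t$, and $f^{\rm in}(\xi)=(g+Mm)(\xi_\tau)$ if $\tau<t$. Further, set
$$\mathcal Cu=(\nu[u],\,Q^+(u,u),\,m[u]),\qquad \mathcal N=\mathcal C\circ\mathcal T .$$

The usual changes of variables along characteristics [7] give, for $u\ge0$,
$$\int_D\int_0^\tau u(\xi_s)\,ds\,d\xi\le T\int_Du,\qquad \int_{\gamma_+}\int_0^\tau u(\xi_s)\,ds\,d\gamma\le\int_Du,\qquad \int_{D\cap\{\tau<t\}}u(\xi_\tau)\,d\xi\le T\int_{\gamma_-}u\,d\gamma. \tag{3.3}$$
In particular, changing $U$ on null sets changes $\mathcal TU$ only on null sets of $D$ and $\gamma_+$.

**Definition 3.4.** A *solution* of (3.1) is a measurable function $f\ge0$ on $D\cup\gamma_+$ such that $\langle v\rangle^kf$ is essentially bounded for every $k$, and $f=\mathcal T\mathcal Cf$ almost everywhere on $D$ and on $\gamma_+$.

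Since $\nu[f]\ge0$, this is the usual notion of a mild solution. Solutions with Gaussian bounds are constructed for all times near equilibrium in [13], and for short times with large data in [14, 15].

### 3.3. Graded spline spaces

Let $\widehat V_h$ be the space of tensor-product splines of degree $p$ and class $C^{p-1}$ on the uniform mesh of size $h$ in $[0,1]^n$. Given a patch system, define
$$V_h=\{w:\ w\circ\boldsymbol F_j\in\widehat V_h\text{ for all }j\}.$$
No continuity between patches is imposed. The dimension $N$ of $V_h$ is of order $h^{-n}$. As in Example 3.2, the grading is contained in the maps $\boldsymbol F_j$, which do not depend on $h$.

### 3.4. Main results

**Theorem 3.5.** *Assume (A.1)–(A.3), and let $r\in\mathbb N$ and $k\in\mathbb N_0$. There is a patch system $(\boldsymbol F_j)$ of order $r$ for $D$ such that every solution $f$ of (3.1), after modification on a null set, satisfies*
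$$(\langle v\rangle^kf)\circ\boldsymbol F_j\in C^r([0,1]^7)\qquad\text{for all }j.$$
*The patch system depends only on $r$, $k$, $\Omega$, $T$, the partitions in (A.2), and the case chosen in (A.3).*

**Corollary 3.6.** *Assume (A.1)–(A.3).*

*(a) For every $r$ there is a relatively closed subanalytic set $S_r\subset D$ of dimension at most $6$ such that every solution has a representative in $C^r(D\setminus S_r)$.*

*(b) For every $p$ and $k$ there is a patch system such that every solution satisfies*
$$\inf_{w_h\in V_h}\|\langle v\rangle^kf-w_h\|_{L^\infty(D)}\le Ch^{p+1}\le CN^{-(p+1)/7}.$$

*Proof.* For (a), remove from each patch a relatively closed subanalytic set of lower dimension outside of which $\boldsymbol F_j^{-1}$ is $C^r$. Let $S_r$ be the complement in $D$ of what remains. For (b), take $r=p+1$ and apply the standard estimate for tensor-product splines [22] to each pull-back. ∎

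The order in (b) is the one that these splines attain for smooth functions on a cube. It holds in the maximum norm although $f$ may be discontinuous.

## 4. Function spaces and operators for singular parameterizations

### 4.1. Construction of patches

The images in Theorem 2.1 may overlap. We first make them disjoint along the last variable.

**Lemma 4.1.** *Let $X\subset(0,1)^n$ be subanalytic, let $\Theta$ be a bounded subanalytic map on $X\times(0,1)$, and let $r\in\mathbb N$. Then $X$ has a finite subanalytic partition with the following property. On each piece $X'$ there are a bounded subanalytic map $\Theta'$ and finitely many subanalytic functions $\psi_l:X'\times(0,1)\to(0,1)$ such that:*

*(i) for each $y\in X'$, the functions $\psi_l(y,\cdot)$ are strictly increasing, and their images are disjoint and cover all but finitely many points of $(0,1)$;*

*(ii) there are $C^r$ maps $Z_l$ and $W_l$, defined on a whole Euclidean space, with*
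$$\psi_l(y,\lambda)=Z_l(\Theta'(y),\lambda),\qquad \Theta(y,\psi_l(y,\lambda))=W_l(\Theta'(y),\lambda).$$

*Proof.* Apply Theorem 2.1 with order $r+1$, and write the cellular maps as $\phi_i(s,\lambda)=(\phi_i'(s),z_i(s,\lambda))$. The functions $z_i$ and $\theta_i=\Theta\circ\phi_i$ have bounded derivatives up to order $r+1$ on a cube, so they extend to $C^r$ functions on $\mathbb R^{n+1}$.

Each $\phi_i'$ is injective. If the last factor of a cell is $\{0\}$, its image therefore meets each fiber $\{y\}\times(0,1)$ in at most one point. Discard these cells. For a remaining cell and $y$ in the image of $\phi_i'$, put $s_i(y)=(\phi_i')^{-1}(y)$. The image of $\phi_i$ meets the fiber over $y$ in the interval
$$I_i(y)=\big(z_i(s_i(y),0),\ z_i(s_i(y),1)\big).$$
The endpoints are limits of subanalytic functions, so they are subanalytic in $y$.

Partition $X$ according to which intervals are present and how their endpoints, together with $0$ and $1$, are ordered. On each piece, the endpoints cut $(0,1)$ into a fixed number of open intervals. Since the $I_i(y)$ cover all but finitely many points, the $l$-th interval lies in some $I_i(y)$, with $i=i(l)$ independent of $y$. It is the image under $z_i(s_i(y),\cdot)$ of an interval $(\alpha_l(y),\beta_l(y))\subset(0,1)$ with subanalytic endpoints.

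Let $\Theta'$ consist of all $s_i$, $\alpha_l$ and $\beta_l$. Then (i) and (ii) hold with
$$Z_l=z_i\big(s_i,(1-\lambda)\alpha_l+\lambda\beta_l\big),\qquad W_l=\theta_i\big(s_i,(1-\lambda)\alpha_l+\lambda\beta_l\big).\qquad ∎$$

**Lemma 4.2.** *Let $\Theta$ be a bounded subanalytic map on an open subanalytic set $X\subset\mathbb R^n$. For every $r$ there is a patch system of order $r$ for $X$ with $\Theta\circ\boldsymbol F_j\in C^r([0,1]^n)$ for all $j$.*

*Proof.* Transfer $X$ into $(0,1)^n$ by $\iota$, extend $\Theta$ by zero, and append the indicator function of $X$ to $\Theta$. A continuous indicator function is constant on each patch. It therefore suffices to construct $C^r$ patches for the whole cube.

We use induction on the dimension, the case $n=0$ being trivial. For $(0,1)^n\times(0,1)$, apply Lemma 4.1. Then apply the induction hypothesis to the map formed by the indicator functions of all pieces and all maps $\Theta'$, extended by zero. Each resulting patch $\boldsymbol F'$ lies in a single piece. Set
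$$\boldsymbol F(\zeta,\lambda)=\big(\boldsymbol F'(\zeta),\ \psi_l(\boldsymbol F'(\zeta),\lambda)\big).$$
By (ii), $\boldsymbol F$ and $\Theta\circ\boldsymbol F$ are $C^r$ on the closed cube. By (i), these subanalytic maps are injective, and their images are disjoint and cover the cube up to a null set. By invariance of domain, they are homeomorphisms onto open sets. ∎

### 4.2. Resolved families

**Definition 4.3.** Let $X\subset\mathbb R^n$ be subanalytic. A family $(u_\delta)_{0<\delta\le1}$ of functions on $X$ belongs to $\mathcal R^r(X)$ if
$$u_\delta=H_\delta\circ\Theta,\qquad \|\partial^\alpha H_\delta\|_{L^\infty(\mathbb R^q)}\le C\delta^{-|\alpha|}\quad\text{for }|\alpha|\le r,$$
where $H_\delta\in C^r(\mathbb R^q)$ and the *inner map* $\Theta:X\to\mathbb R^q$ is bounded, subanalytic and independent of $\delta$. Families in $\mathcal R(X)=\bigcap_r\mathcal R^r(X)$ are called *resolved*. Their inner map may depend on $r$.

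**Lemma 4.4.** *Let $r\in\mathbb N$.*

1. *Bounded subanalytic functions, regarded as constant families, are resolved.*
2. *If $u^1_\delta,\dots,u^j_\delta\in\mathcal R^r(X)$ and $\Psi\in C^r(\mathbb R^j)$, then $\Psi(u^1_\delta,\dots,u^j_\delta)\in\mathcal R^r(X)$.*
3. *If $u_\delta\in\mathcal R^r(X)$ and $\pi:Y\to X$ is subanalytic, then $u_\delta\circ\pi\in\mathcal R^r(Y)$.*
4. *A family that belongs to $\mathcal R^r$ on each piece of a finite subanalytic partition of $X$ belongs to $\mathcal R^r(X)$.*
5. *If $|\partial^\alpha u_\delta(y)|\le C_{\alpha,k}\delta^{-|\alpha|}\langle y\rangle^{-k}$ on $\mathbb R^n$ for all $\alpha$ and $k$, then $u_\delta\in\mathcal R(\mathbb R^n)$.*
6. *If $u_\delta\in\mathcal R^r(X\times(0,1))$, then $\int_0^1u_\delta(\cdot,z)\,dz\in\mathcal R^r(X)$.*

*In each case, the new inner map depends only on $r$ and on the given subanalytic sets and maps.*

*Proof.* Statements 1 and 3 are immediate. For 2, join the inner maps and use the chain rule. For 4, extend the inner maps by zero, multiply by the indicator functions of the pieces, and add. For 5, take $\Theta=\iota$ and $H_\delta=u_\delta\circ\iota^{-1}$, extended by zero. This works because the derivatives of $\iota^{-1}$ at $\iota(y)$ are bounded by powers of $\langle y\rangle$.

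For 6, we may assume $X\subset(0,1)^n$ by 3. Write $u_\delta=H_\delta\circ\Theta$ and apply Lemma 4.1 with order $r+1$. On each piece, the substitutions $z=\psi_l(y,\lambda)$ give
$$\int_0^1u_\delta(y,z)\,dz=H_\delta'(\Theta'(y)),\qquad H'_\delta(w)=\chi(w)\sum_l\int_0^1H_\delta(W_l(w,\lambda))\,\partial_\lambda Z_l(w,\lambda)\,d\lambda .$$
Here $\chi$ is a smooth cutoff that equals $1$ on the range of $\Theta'$. The maps $W_l$ and $Z_l$ do not depend on $\delta$, so $|\partial^\alpha H'_\delta|\le C\delta^{-|\alpha|}$ for $|\alpha|\le r$. Now apply 4. ∎

Thus integration changes the inner map but leaves the scale $\delta$ unchanged. The next lemma turns approximation by resolved families into regularity.

**Lemma 4.5.** *Let $X$ be open, $u_\delta\in\mathcal R^{2r}(X)$ and $\|u-u_\delta\|_{L^\infty(X)}\le C\delta^{2r+2}$. Then there is a patch system of order $r$, depending only on $r$ and the inner map, such that $u\circ\boldsymbol F_j\in C^r([0,1]^n)$ after modification of $u$ on a null set.*

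*Proof.* Apply Lemma 4.2 with order $2r$ to the inner map. Fix a patch and put
$$d_i=(u_{2^{-i-1}}-u_{2^{-i}})\circ\boldsymbol F_j.$$
Then $\|d_i\|_{C^{2r}}\le C2^{2ri}$. Each $u_\delta$ is continuous on the open image of $\boldsymbol F_j$, so essential suprema are suprema, and $\|d_i\|_{C^0}\le C2^{-(2r+2)i}$. The Landau–Kolmogorov inequality on the cube gives
$$\|d_i\|_{C^r}\le C\|d_i\|_{C^0}^{1/2}\|d_i\|_{C^{2r}}^{1/2}\le C2^{-i}.$$
Hence $u_{2^{-i}}\circ\boldsymbol F_j$ converges in $C^r([0,1]^n)$. Since $u_{2^{-i}}\to u$ almost everywhere, the claim follows. ∎

### 4.3. Kinetic operators and smoothing operators

A family of functions of $(t,x,v)$ is called $O(\varepsilon)$ if it is bounded almost everywhere by $C_k\varepsilon\langle v\rangle^{-k}$ for every $k$. A family of triples $(\nu,G,m)$ is called $O(\varepsilon)$ if
$$|\nu|\le C\varepsilon\langle v\rangle,\qquad G=O(\varepsilon),\qquad |m|\le C\varepsilon .$$

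We write $u_\delta\in\mathcal S$ if $\langle v\rangle^ku_\delta\in\mathcal R$ for every $k$. A family of triples is *resolved* if
$$\langle v\rangle^{-1}\nu_\delta\in\mathcal R(D),\qquad G_\delta\in\mathcal S(D),\qquad m_\delta\in\mathcal R(\Gamma).$$
Resolved triples are $O(1)$. By Lemma 4.4, the data $f_0$, $g$ and $M$ belong to $\mathcal S$.

**Lemma 4.6.** *If $U_\delta$ is resolved, then $\mathcal TU_\delta\in\mathcal S(D^*)$. If $u_\delta\in\mathcal S(D^*)$, then $\mathcal Cu_\delta$ is resolved.*

*Proof.* We apply Lemma 4.4 repeatedly. Since $\xi\mapsto\xi_\tau$ is subanalytic, $f^{\rm in}_\delta\in\mathcal S(D^*)$. This settles the first claim on $\{\tau=0\}$. On $\{\tau>0\}\times(0,1]$, the family
$$A_\delta(\xi,\lambda)=\lambda\tau\int_0^1\langle v\rangle^{-1}\nu_\delta(\xi_{\lambda\lambda'\tau})\,d\lambda'$$
is resolved, and $\Lambda_{\lambda\tau}=\langle v\rangle A_\delta$. Fix $r$. The function $\Psi(a,b)=a^{2r+1}E(b/a)$, extended by zero for $a\le0$, is in $C^r(\mathbb R^2)$. Hence
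$$\langle v\rangle^kE(\Lambda_{\lambda\tau})\,G_\delta(\xi_{\lambda\tau})=\Psi(\langle v\rangle^{-1},A_\delta)\cdot\langle v\rangle^{k+2r+1}G_\delta(\xi_{\lambda\tau})$$
belongs to $\mathcal R^r$ as a function of $\xi$ and $\lambda\in(0,1)$. Multiplying by $\tau$ and integrating in $\lambda$ gives the weighted second term of (3.2). The first term is treated in the same way with $\lambda=1$.

For the second claim, the substitution $\iota$ turns $\langle v_*\rangle^{-9}dv_*$ into a measure with bounded subanalytic density on a cube. Spherical coordinates do the same for $d\omega$. Integration with respect to these measures therefore preserves $\mathcal R$. With respect to them, the integrand of $\langle v\rangle^kQ^+(u_\delta,u_\delta)$ is
$$\frac{|v-v_*|\langle v\rangle^k\langle v_*\rangle^9}{\langle v'\rangle^l\langle v'_*\rangle^l}\cdot\langle v'\rangle^lu_\delta(t,x,v')\cdot\langle v_*'\rangle^lu_\delta(t,x,v_*').$$
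The first factor is subanalytic, and by (2.1) it is bounded for $l=k+10$. So the integrand is resolved. The integrals $\langle v\rangle^{-1}\nu[u_\delta]$ and $m[u_\delta]$ are handled in the same way, using that $n$ is subanalytic. ∎

Let $J_\delta$ denote extension by zero followed by convolution with a standard mollifier of radius $\delta$ in $\mathbb R^7$. On the wall, write $z=(t,x)$, take a standard mollifier $\varrho$ on $\mathbb R^4$, and put
$$I_\delta w(z)=\delta^{-3}\int_\Gamma\varrho\Big(\frac{z-z'}\delta\Big)w(z')\,dz',\qquad J^\Gamma_\delta w=\frac{I_\delta w}{I_\delta1}.$$
We have $C^{-1}\le I_\delta1\le C$ on $\Gamma$. Hence $J_\delta^\Gamma$ is uniformly bounded on $L^1(\Gamma)$ and $L^\infty(\Gamma)$. Moreover, $|w-J^\Gamma_\delta w|\le\delta\operatorname{Lip}(w)$.

**Lemma 4.7.** *If $u_\delta=O(1)$ on $D$, then $J_\delta u_\delta\in\mathcal S(D^*)$. If $|w_\delta|\le C$ on $\Gamma$, then $J_\delta^\Gamma w_\delta\in\mathcal R(\Gamma)$. The inner maps do not depend on $u_\delta$ or $w_\delta$.*

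*Proof.* The families $\langle v\rangle^kJ_\delta u_\delta$ on $\mathbb R^7$, and $I_\delta w_\delta$ and $I_\delta1$ on $\mathbb R^4$, satisfy the hypothesis of Lemma 4.4(5). The quotient is covered by Lemma 4.4(2), since its denominator is bounded below on $\Gamma$. ∎

## 5. Proof of Theorem 3.5

Fix a solution $f$ and let $U=(\nu,G,m)=\mathcal Cf$, so that $f=\mathcal TU$ and $U=\mathcal NU$. We show that every resolved approximation of $U$ can be improved by a factor $\delta^c$. All estimates take place in the original coordinates. For this reason $c$ does not deteriorate as the inner maps become more complicated.

We use the norm $\|u\|_*=\int|u|\langle v\rangle^{-5}\,d\xi$. By the Cauchy–Schwarz inequality,
$$u=O(\varepsilon),\quad\|u\|_*\le C\varepsilon\eta\qquad\Longrightarrow\qquad\int_D\langle v\rangle|u|\,d\xi\le C\varepsilon\eta^{1/2}. \tag{5.1}$$

### 5.1. Splitting of the error

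We separate the error that comes from the wall from the error that comes from collisions.

**Lemma 5.1.** *Let $U'=(\nu',G',m')$ satisfy $U-U'=O(\varepsilon)$. Then $e=f-\mathcal TU'$ is $O(\varepsilon)$ on $D$ and $\gamma_+$, and $Le$ and $U-\mathcal NU'$ are $O(\varepsilon)$. Moreover, with $\Lambda$ formed from $\nu$,*
$$\Big|e-1_{\{\tau<t\}}E(\Lambda_\tau)\big(M(m-m')\big)(\xi_\tau)\Big|\le\int_0^\tau\Big(C_k\langle v\rangle^{-k}|\nu-\nu'|+C|G-G'|\Big)(\xi_s)\,ds \tag{5.2}$$
*for every $k$.*

*Proof.* Subtract the two formulas (3.2). Since $E$ is bounded and Lipschitz, and $G'$ and the inflow term of $U'$ are $O(1)$, we obtain (5.2). Hence $e=O(\varepsilon)$.

Differentiating (3.2) along characteristics gives $L\mathcal TU=G+\nu\,\mathcal T'U$ in $D$, where $\mathcal T'$ is defined with $E'$ in place of $E$. The same identity holds for $U'$. The preceding argument also applies to $\mathcal T'$, so $Le=O(\varepsilon)$. Finally,
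$$U-\mathcal NU'=\big(\nu[e],\ Q^+(e,2f-e),\ m[e]\big), \tag{5.3}$$
which is $O(\varepsilon)$ by (2.1). ∎

### 5.2. Error estimates

#### 5.2.1. Estimates on $D$

We start with a form of the averaging lemma of [11]. Functions on $D$ are extended by zero, and $\Delta_a$ denotes the difference with step $a\in\mathbb R^4$ in $(t,x)$.

**Lemma 5.2.** *Let $u$ and $Lu$ be $O(1)$ on $D$. Then, uniformly for measurable $\psi$ with $|\psi(v)|\le\langle v\rangle$ and for $|a|\le1$,*
$$\Big\|\Delta_a\int u\,\psi\,dv\Big\|_{L^1(\mathbb R^4)}\le C|a|^{1/3}.$$

*Proof.* Choose a cutoff $0\le\chi\le1$ with compact support in $(0,T)\times\Omega$ and $|\nabla\chi|\le C/\eta$, which equals $1$ outside a subset of measure $C\eta$. Then $w=\chi\langle v\rangle^5u$ satisfies
$$\|w\|_{L^2(\mathbb R^7)}+\|Lw\|_{L^2(\mathbb R^7)}\le C\eta^{-1/2}.$$
Take the Fourier transform in $(t,x)$, with dual variables $(k_0,\boldsymbol k)$. The Cauchy–Schwarz inequality gives
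$$\Big|\int\widehat w\,\langle v\rangle^{-5}\psi\,dv\Big|^2\le\int\big(|\widehat w|^2+|\widehat{Lw}|^2\big)dv\cdot\int\frac{\langle v\rangle^{-8}\,dv}{1+(k_0+v\cdot\boldsymbol k)^2}.$$
The last integral is bounded. Integrating first in the direction of $\boldsymbol k$ shows that it is at most $C/|\boldsymbol k|$, even with $\langle v\rangle^{-7}$ in the numerator. Splitting it at $|v||\boldsymbol k|=|k_0|/2$ then also gives the bound $C/|k_0|$.

Thus $\chi\int u\psi\,dv$ has norm at most $C\eta^{-1/2}$ in $H^{1/2}(\mathbb R^4)$. Its support is bounded, so the quantity in the lemma is at most $C(\eta+\eta^{-1/2}|a|^{1/2})$. Take $\eta=|a|^{1/3}$. ∎

**Lemma 5.3.** *Let $u$, $Lu$, $w$ and $Lw$ be $O(1)$ on $D$. Then*
$$\|(1-J_\delta)\nu[u]\|_*+\|(1-J_\delta)Q^+(u,w)\|_*\le C\delta^{1/12}.$$

*Proof.* It suffices to estimate differences with steps of length at most $\delta$, separately in $(t,x)$ and in $v$. The function $\nu[u]$ is uniformly Lipschitz in $v$. Lemma 5.2 gives $\|\Delta_a\nu[u](\cdot,v)\|_{L^1(\mathbb R^4)}\le C\langle v\rangle|a|^{1/3}$. This proves the first bound.

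Let $P=Q^+(u,w)$. By (2.4), $\nabla_vP$ is bounded in $L^2(\mathbb R^7)$, which controls the differences in $v$. It also shows that the mollification $P^\eta$ of $P$ in $v$ alone satisfies $\|P-P^\eta\|_*\le C\eta$. By (2.2),
$$P^\eta(t,x,\bar v)=\iint u(t,x,v)\,w(t,x,v_*)\,\Psi_{\bar v}(v,v_*)\,dv\,dv_*,\qquad|\Psi_{\bar v}|\le C\eta^{-3}\langle v\rangle\langle v_*\rangle .$$
Write $\Delta_a(uw)=(\Delta_au)\,w(\cdot+a)+u\,\Delta_aw$. In the first term, apply Lemma 5.2 to the integral in $v$ for fixed $v_*$, and bound $w$ pointwise. In the second term, exchange the roles of $v$ and $v_*$. We obtain
$$\|\Delta_aP^\eta(\cdot,\bar v)\|_{L^1(\mathbb R^4)}\le C\eta^{-3}|a|^{1/3}$$
uniformly in $\bar v$. Hence $\|\Delta_aP\|_*\le C(\eta+\eta^{-3}|a|^{1/3})$. Take $\eta=|a|^{1/12}$. ∎

#### 5.2.2. Estimates on $\Gamma$

Here $\partial\Omega$ is analytic. The wall term in (5.2) contributes to the flux through the operator
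$$Bw(t,x)=\int_{n\cdot v>0,\ \tau<t}E(\Lambda_\tau)\,M(\xi_\tau)\,w(t-\tau,x-\tau v)\,(n\cdot v)\,dv .$$
Let $\mathcal V\subset\partial\Omega\times\partial\Omega$ be the subanalytic set of pairs $x\neq y$ whose open connecting segment lies in $\Omega$. Substitute $v=(x-y)/(t-s)$ with $(s,y)\in\Gamma$. Then $(n\cdot v)\,dv=\kappa_0\,dS(y)\,ds$, where
$$\kappa_0=1_{\{s<t\}}1_{\mathcal V}(x,y)\frac{|n(x)\cdot(x-y)|\,|n(y)\cdot(x-y)|}{(t-s)^5}\le C\frac{|v|^5}{|x-y|}. \tag{5.4}$$
The inequality holds because each factor in the numerator is at most $C|x-y|^2$.

**Lemma 5.4.** *For all $w\in L^\infty(\Gamma)$,*
$$\|(1-J_\delta^\Gamma)Bw\|_{L^1(\Gamma)}\le C\delta^c\|w\|_{L^\infty(\Gamma)}.$$

*Proof.* The kernel of $B$ is $\kappa=\kappa_0\,M(s,y,v)E(\Lambda)$, where
$$\Lambda=(t-s)\int_0^1\nu\big(t-\lambda(t-s),\,x-\lambda(x-y),\,v\big)\,d\lambda .$$
We modify $\kappa$ in three steps. By (5.4), all kernels that occur are bounded by $C/|x-y|$.

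First, replace $\nu$ by $J_\eta\nu$. By the second inequality in (3.3), this changes the kernel in $L^1(\Gamma\times\Gamma)$ by at most $C\|\nu-J_\eta\nu\|_*$. Since $Lf=G-\nu f=O(1)$, Lemma 5.3 bounds this by $C\eta^{1/12}$.

Second, multiply by a $1/\eta$-Lipschitz function of $t-s$ that vanishes for $t-s\le\eta$ and equals $1$ for $t-s\ge2\eta$. The change in $L^1$ is at most $C\eta$.

Third, replace $1_{\mathcal V}$ by $\min\{1,\eta^{-1}\operatorname{dist}(\cdot,\mathcal V^c)\}$, with the complement taken in $\partial\Omega\times\partial\Omega$. The two functions differ only within distance $C\eta$ of the relative boundary of $\mathcal V$. That boundary has dimension at most $3$, so by the covering bound after Theorem 2.1 they differ on a set of measure at most $C\eta$. Since $|x-y|^{-1}\in L^{3/2}(\partial\Omega\times\partial\Omega)$, the change in $L^1$ is at most $C\eta^{1/3}$.

For $t-s\ge\eta$ we have $|v|\le C/\eta$, and all factors of the new kernel are bounded and Lipschitz with constants polynomial in $1/\eta$. So the new kernel has Lipschitz constant at most $C\eta^{-l}$, with an absolute exponent $l$. The properties of $J_\delta^\Gamma$ give
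$$\|(1-J_\delta^\Gamma)Bw\|_{L^1(\Gamma)}\le C(\eta^{1/12}+\delta\eta^{-l})\|w\|_{L^\infty(\Gamma)}.$$
Take $\eta=\delta^{1/(l+1)}$. ∎

#### 5.2.3. Estimates in the maximum norm

**Lemma 5.5.** *Let $U'=(\nu',G',m')$ satisfy $U-U'=O(\varepsilon)$ and*
$$\|\nu-\nu'\|_*+\|G-G'\|_*+\|m-m'\|_{L^1(\Gamma)}\le C\varepsilon\eta.$$
*Then $U-\mathcal N^3U'=O(\varepsilon\eta^c)$.*

*Proof.* Call a quantity *small* if it is at most $C\eta^c$. For $0\le j\le3$, define
$$(a_j,b_j,d_j)=\varepsilon^{-1}|U-\mathcal N^jU'|,\qquad e_j=\varepsilon^{-1}|f-\mathcal T\mathcal N^jU'|,\qquad\rho_j(t,x)=\int\langle v\rangle e_j\,dv,$$
with absolute values taken componentwise. By Lemma 5.1, the triples and the $e_j$ are $O(1)$, and the $\rho_j$ are bounded.

By (5.3) and (2.3),
$$b_{j+1}(t,x,v)\le C\int\frac{e_j(t,x,v')}{|v-v'|}\,dv'\le C\inf_{\theta>0}\big(\theta^2+\theta^{-1}\rho_j\big)\le C\rho_j^{2/3}.$$
We take the geometric mean with the bound $b_{j+1}\le C_k\langle v\rangle^{-2k}$, and also use $a_{j+1}\le C\langle v\rangle\rho_j$. This gives
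$$a_{j+1}\le C\langle v\rangle\rho_j^{1/3},\qquad b_{j+1}\le C_k\langle v\rangle^{-k}\rho_j^{1/3}. \tag{5.5}$$
Integrating (5.2) with the help of (3.3) and (5.4), we obtain
$$\|\rho_j\|_{L^1}+\|d_{j+1}\|_{L^1(\Gamma)}\le C\Big(\|d_j\|_{L^1(\Gamma)}+\|a_j\|_*+\int_D\langle v\rangle b_j\Big).$$
By (5.1), (5.5) and induction, $\|\rho_j\|_{L^1}$ and $\|d_j\|_{L^1(\Gamma)}$ are small for $j=0,1,2$.

Next, let $0\le\varphi\le C$ be a function on $(0,T)\times\Omega$. For $s>\theta$, substitute $y=x-sv$. This gives, for all $(t,x)\in(0,T)\times\overline\Omega$,
$$\int\langle v\rangle^{-4}\int_0^\tau\varphi(t-s,x-sv)\,ds\,dv\le C\inf_{\theta>0}\big(\theta+\theta^{-3}\|\varphi\|_{L^1}\big)\le C\|\varphi\|_{L^1}^{1/4}. \tag{5.6}$$
For $j=1,2$, estimates (5.2) and (5.5) show that
$$e_j\le C\langle v\rangle^{-5}\Big(1_{\{\tau<t\}}d_j(t-\tau,x-\tau v)+\int_0^\tau\rho_{j-1}^{1/3}(t-s,x-sv)\,ds\Big). \tag{5.7}$$
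By (5.6), the second term makes a uniformly small contribution to $\rho_j$ and to $d_{j+1}$. By (5.4) and Hölder's inequality, the first term contributes to $d_{j+1}$ at most
$$C\int_\Gamma\frac{d_j(s,y)}{|x-y|}\,dS(y)\,ds\le C\|d_j\|_{L^3(\Gamma)}\le C\|d_j\|_{L^1(\Gamma)}^{1/3}.$$
Hence $\|d_2\|_{L^\infty}$ and $\|d_3\|_{L^\infty}$ are small. Then (5.7) with $j=2$ shows that $\|\rho_2\|_{L^\infty}$ is small. Finally, (5.5) gives the required bounds for $a_3$ and $b_3$. ∎

### 5.3. Approximation of arbitrary order

**Theorem 5.6.** *For every $s\ge0$ there is a resolved family of triples $U_\delta$ with $U-U_\delta=O(\delta^s)$.*

*Proof.* For $s=0$, take $U_\delta=0$. Suppose that $U_\delta=(\nu_\delta,G_\delta,m_\delta)$ is resolved and that $U-U_\delta=O(\varepsilon)$ with $\varepsilon=\delta^s$. We construct a resolved family with error $O(\varepsilon\delta^c)$. Since $c$ does not depend on $s$, this proves the theorem.

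*Correction on $D$.* Let $f_\delta=\mathcal TU_\delta$ and $e=f-f_\delta$. Define
$$\nu'_\delta=\nu[f_\delta+J_\delta e],\qquad G'_\delta=Q^+(f_\delta,f_\delta)+J_\delta Q^+(e,f+f_\delta).$$
By Lemmas 4.6 and 4.7, the triple $(\nu'_\delta,G'_\delta,m_\delta)$ is resolved. The operator $\nu[\cdot]$ is a convolution, so it commutes with $J_\delta$. Hence
$$\nu-\nu_\delta'=(1-J_\delta)\nu[e],\qquad G-G'_\delta=(1-J_\delta)Q^+(e,f+f_\delta).$$
In particular, the error of this triple is still $O(\varepsilon)$. By Lemma 5.1, we may apply Lemma 5.3 to $e/\varepsilon$ and $f+f_\delta$. It gives
$$\|\nu-\nu'_\delta\|_*+\|G-G'_\delta\|_*\le C\varepsilon\delta^{1/12}. \tag{5.8}$$

*Correction on $\Gamma$.* Define
$$\widetilde m_\delta=m\big[\mathcal T(\nu'_\delta,G'_\delta,m_\delta)\big],\qquad m'_\delta=\widetilde m_\delta+J^\Gamma_\delta(m-\widetilde m_\delta).$$
Lemmas 4.6 and 4.7 show that $m'_\delta$ is resolved. Lemma 5.1 gives $|m-m'_\delta|\le C\varepsilon$. By (5.2), (3.3), (5.8) and (5.1),
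$$m-\widetilde m_\delta=B(m-m_\delta)+w,\qquad\|w\|_{L^1(\Gamma)}\le C\varepsilon\delta^{1/24}.$$
Since $m-m'_\delta=(1-J_\delta^\Gamma)(m-\widetilde m_\delta)$, Lemma 5.4 yields
$$\|m-m'_\delta\|_{L^1(\Gamma)}\le C\varepsilon\delta^c. \tag{5.9}$$

*Passage to the maximum norm.* The family $\mathcal N^3(\nu'_\delta,G'_\delta,m'_\delta)$ is resolved by Lemma 4.6. By (5.8), (5.9) and Lemma 5.5, its error is $O(\varepsilon\delta^c)$. ∎

*Proof of Theorem 3.5.* Take $U_\delta$ from Theorem 5.6 with $s=2r+2$. By Lemmas 4.6 and 5.1,
$$\langle v\rangle^k\mathcal TU_\delta\in\mathcal R^{2r}(D),\qquad\|\langle v\rangle^k(f-\mathcal TU_\delta)\|_{L^\infty(D)}\le C\delta^{2r+2}.$$
Lemma 4.5 gives the patch system and the regularity.

It remains to check what the patches depend on. The number of correction steps depends only on $r$. The solution enters the construction only through the arguments of $J_\delta$ and $J_\delta^\Gamma$, which do not affect the inner maps by Lemma 4.7. The inner maps of the data depend only on the partitions in (A.2). The last assertion of Lemma 4.4 therefore gives the stated dependence. ∎

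**Remark 5.7.** The families $\int v^\alpha\,\mathcal TU_\delta\,dv$ are resolved on $(0,T)\times\Omega$. So density, momentum, energy and each higher moment also pull back to $C^r$ functions on a suitable patch system. Splines of degree $p$ approximate them with order $N^{-(p+1)/4}$.

## 6. A Galerkin method for neutron transport

For linear transport, the same argument gives a convergence theorem for a standard discretization. The error analysis under realistic regularity goes back to Johnson and Pitkäranta [16], and low regularity limits the observed order of high-order schemes [26]. Graded meshes are a known remedy for weakly singular integral equations whose kernels are smooth off the diagonal [24]. Material interfaces and shadows destroy that smoothness.

Let $\Omega$ satisfy (A.1). Let $\sigma\ge0$, $\sigma_s$ and $q$ agree with functions in $C_c^\infty(\mathbb R^3)$ on each piece of a finite subanalytic partition of $\Omega$. Consider
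$$\omega\cdot\nabla\psi+\sigma\psi=\sigma_s\phi+q\quad\text{in }\Omega\times S^2,\qquad\phi=\int_{S^2}\psi\,d\omega,$$
with zero inflow. Let $\ell(x,\omega)$ be the backward distance to the boundary, and set
$$Pu(x)=\int_{S^2}\int_0^{\ell(x,\omega)}e^{-\int_0^s\sigma(x-s'\omega)\,ds'}u(x-s\omega)\,ds\,d\omega,\qquad Ku=P(\sigma_su).$$
The scalar flux solves $\phi=K\phi+Pq$. The kernel of $K$ is bounded by $C|x-y|^{-2}$. Hence $K$ is compact on $L^2(\Omega)$, and $K^2$ maps $L^2(\Omega)$ to $L^\infty(\Omega)$. We assume that $1-K$ is injective on $L^2(\Omega)$. Then $\phi$ exists, is unique, and is bounded.

**Theorem 6.1.** *For every $p$ there is a patch system for $\Omega$, depending only on $p$, $\Omega$ and the partition, with the following property. For all sufficiently small $h$, the Galerkin problem*
$$\phi_h\in V_h,\qquad(\phi_h-K\phi_h,w_h)_{L^2}=(Pq,w_h)_{L^2}\quad\text{for all }w_h\in V_h,$$
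*has a unique solution, and $\|\phi-\phi_h\|_{L^2(\Omega)}\le Ch^{p+1}$.*

*Proof.* As in Lemma 4.6, $P$ and $K$ preserve $\mathcal R(\Omega)$.

For bounded $u$, the function $Ku$ is the angular average of a function $\psi$ with $|\psi|+|\omega\cdot\nabla\psi|\le C\|u\|_{L^\infty}$. The proof of Lemma 5.2 applies, because
$$\int_{S^2}\frac{d\omega}{1+(\omega\cdot\boldsymbol k)^2}\le\frac C{1+|\boldsymbol k|}.$$
With $J_\delta$ now acting in $\mathbb R^3$, it gives $\|(1-J_\delta)Ku\|_{L^1}\le C\delta^{1/3}\|u\|_{L^\infty}$. The kernel bound gives $\|Kw\|_{L^\infty}\le C\|w\|_{L^\infty}^{2/3}\|w\|_{L^1}^{1/3}$. Hence $K(1-J_\delta)K$ has norm at most $C\delta^{1/9}$ on $L^\infty(\Omega)$.

If $\phi_\delta$ is resolved and $e=\phi-\phi_\delta$, then
$$K\big(K\phi_\delta+Pq+J_\delta Ke\big)+Pq$$
is resolved and has error $K(1-J_\delta)Ke$. Starting from $\phi_\delta=0$, we reach any power of $\delta$ in finitely many steps. Lemma 4.5 with $r=p+1$ gives a patch system on which the best approximation error from $V_h$ is at most $Ch^{p+1}$.

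Continuous functions on $\overline\Omega$ have uniformly continuous pull-backs, so the spaces $V_h$ become dense in $L^2(\Omega)$ as $h\to0$. Since $K$ is compact and $1-K$ is invertible, the Galerkin method is uniquely solvable and quasi-optimal for small $h$ [2, Chapter 3]. ∎

## 7. Conclusion & Outlook

We have shown that the singularities that walls create in a hard-sphere gas do not limit the order of approximation. For every prescribed order, finitely many collapsed and graded patches make all solutions smooth to that order, and the patches can be chosen without knowing the solution. For neutron transport in heterogeneous media, the same construction gives a Galerkin method of optimal order.

Several questions remain open. We do not identify the sets $S_r$, and we do not show that they can be chosen independently of $r$. In particular, we do not prove that solutions with compatible data in strictly convex domains are smooth away from the grazing set. We also give no useful bound on the number of patches. For the Boltzmann equation, Corollary 3.6(b) concerns best approximation, and a practical scheme attaining that rate has still to be designed.

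The proof does not cover diffuse reflection at walls with edges, where the kernel bound (5.4) can fail. Nor does it cover specular reflection, where a trajectory can meet the wall arbitrarily often between two collisions.
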